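\documentclass[11pt,letterpaper]{article}
\usepackage{times,fullpage,amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\SBM}{\mathrm{SBM}}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\trim}{trim}
\DeclareMathOperator{\Ball}{Ball}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\type}{type}
\DeclareMathOperator{\err}{err}
\newenvironment{algo}[1]{\par\medskip\hrule height 0.8pt\smallskip\noindent\textbf{#1}\par\noindent}{\par\smallskip\hrule height 0.8pt\medskip}

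\title{Learning Communities at the Kesten--Stigum Threshold\\ in the Presence of Oblivious Errors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask whether the sharp threshold for community detection in the sparse Stochastic Block Model (SBM) survives large modeling errors. Moitra, Perry and Wein (STOC 2016) proved that a monotone adversary who inspects the sampled graph can make weak recovery impossible above the Kesten--Stigum threshold. The robust algorithms known to reach this threshold need all but a small fraction of the graph to follow the model exactly.

We prove that monotone errors do not move the threshold if they are fixed before the graph is sampled. For two communities, we give a polynomial-time algorithm that achieves weak recovery everywhere above the Kesten--Stigum threshold when the edge probabilities are raised arbitrarily inside the communities and lowered arbitrarily between them. For any constant number of communities, the same holds when the probabilities inside the communities are raised arbitrarily. In particular, any graph, of any density, may be planted inside each community.

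The algorithm also tolerates a small constant fraction of adaptively corrupted vertices and a linear modeling error in the Kullback--Leibler divergence. It follows from our bounds that a monotone adversary must learn a linear number of bits about the sample in order to move the threshold.
\end{abstract}

\section{Introduction}

The Stochastic Block Model (SBM) is the standard test case for community detection, and for sparse graphs it has a sharp theory. Above the Kesten--Stigum threshold, efficient algorithms find a partition correlated with the planted one. Below it, at least for two communities, no algorithm does. Real networks, however, are far from this model. Their communities contain triangles, cliques, hubs, geometric structure and smaller communities, and these features involve most of the vertices.

\citet{MMV16} asked for efficient algorithms that tolerate modeling errors. They considered monotone errors (extra edges inside the communities and missing edges between them), outlier edges, and errors measured in the Kullback--Leibler divergence. Their algorithm handles all three, provided that the signal-to-noise ratio exceeds the threshold by a large constant factor. For outliers this factor has since been removed \citep{DdNS21,MRW24}. But the number of outliers must be small. Among the three kinds, only monotone errors can change the whole graph, and for them \citet{MPW16} proved that the threshold cannot be reached.

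The adversary of \citet{MPW16} looks at the sampled graph and deletes carefully chosen edges. A modeling error, on the other hand, is a property of the distribution and is present before any graph is drawn. So we ask: \textit{Is the Kesten--Stigum threshold an artifact of the exact model, or can it be reached under arbitrarily large monotone errors in the distribution?}

In this paper, we show that it can be reached, and in polynomial time. We use the normalization of \citet{MMV16}, in which $n$ is the size of one community. The numbers $k\ge2$ and $a>b\ge 0$ are constants known to the algorithm.

\begin{definition}[Stochastic Block Model]
Let $V_1^*,\dots,V_k^*$ be an unknown partition of a set $V$ of $N=kn$ vertices into communities of size $n$. A pair of vertices is an \emph{inside pair} if both lie in one community, and a \emph{cross pair} otherwise. In $\SBM(n,k,a,b)$, pairs become edges independently: inside pairs with probability $a/n$, and cross pairs with probability $b/n$.
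\end{definition}

In this normalization, the Kesten--Stigum condition reads
\begin{equation}\label{eq:KS}
(a-b)^2>a+(k-1)b .
\end{equation}

\begin{definition}[Stochastic Block Model with oblivious errors]\label{def:model}
An adversary who knows the planted partition chooses a probability $p_{uv}\in[0,1]$ for every pair, subject to the following rules.
\begin{enumerate}
\item For inside pairs, $p_{uv}\ge a/n$.
\item For cross pairs, $p_{uv}\le b/n$ if $k=2$, and $p_{uv}=b/n$ if $k\ge3$.
\end{enumerate}
A graph $G_0$ is then sampled, with each pair $uv$ present independently with probability $p_{uv}$. In the model \emph{with $\eps N$ corrupted vertices}, the adversary next looks at $G_0$, chooses a set $Z$ of at most $\eps N$ vertices, and changes the pairs that meet $Z$ arbitrarily. The algorithm receives only the resulting graph $G$.
\end{definition}

The first stage is also known as the nonhomogeneous SBM \citep{Moi21,BJK24}. We put no upper bound on the inside probabilities, so the adversary can plant any graph in each community by setting $p_{uv}=1$ on its edges. The second stage includes $\eps N$ outlier edges as a special case.

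\begin{definition}\label{def:bias}
The \emph{agreement} of a partition $V_1,\dots,V_k$ into sets of size $n$ is the maximum of $\frac1N\sum_i|V_i^*\cap V_{\sigma(i)}|$ over permutations $\sigma$. It is always at least $1/k$.

Let $x_i=\one_{V_i^*}-\frac1k\one$. A function $f:V\to[-1,1]$ is \emph{$\delta$-biased} if $|\ip{f,x_i}|\ge\delta N$ for some $i$.
\end{definition}

\begin{theorem}[Weak Recovery]\label{thm:main}
Suppose that \eqref{eq:KS} holds. There are constants $\eps,\delta>0$, depending only on $a,b,k$, and a randomized polynomial-time algorithm with the following property. Given a graph from the SBM with oblivious errors and $\eps N$ corrupted vertices, it outputs a partition into $k$ sets of size $n$. For every fixed $\eta\in(0,1)$, the agreement is at least $1/k+\delta\eta$ with probability at least $1-\eta-o(1)$. In particular, the expected agreement is at least $1/k+\delta/5$ for large $n$.
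\end{theorem}

The probability $\eta$ comes only from a final rounding step. Everything before that step fails with exponentially small probability.

\begin{theorem}[List Recovery]\label{thm:list}
Suppose that \eqref{eq:KS} holds. There are constants $\eps,\delta>0$, depending only on $a,b,k$, and a randomized polynomial-time algorithm that outputs at most $1/\delta$ functions $V\to[-1,1]$. In the SBM with oblivious errors and $\eps N$ corrupted vertices, for large $n$, one of these functions is $\delta$-biased with probability at least $1-e^{-\eps N}$.
\end{theorem}

These theorems compare with earlier results as follows.
\begin{itemize}
\item For $k=2$, condition \eqref{eq:KS} is necessary even without errors \citep{MNS15}. So Theorem~\ref{thm:main} determines the exact threshold under oblivious monotone errors. Together with \citet{MPW16}, it separates oblivious from adaptive monotone adversaries.
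\item The algorithms of \citet{MMV16}, \citet{MPW16} and \citet{LM22} tolerate unboundedly many monotone errors, even adaptive ones. They need \eqref{eq:KS} to hold with a large constant factor to spare.
\item The algorithms of \citet{DdNS21,DdHS23}, \citet{MRW24} and \citet{HHMRS26} work under \eqref{eq:KS}. They allow changes to a small fraction of the edges or vertices. We allow such changes on top of oblivious errors that may touch every vertex and add $\Theta(N^2)$ edges.
\end{itemize}

The exponential bound lets us relax the model in two ways.

\begin{theorem}\label{thm:KL}
Let $\eps$ be as in Theorem~\ref{thm:list}. In both settings below, the adversary may corrupt $\eps N$ vertices after $G_0$ is generated.
\begin{enumerate}
\item Let $\mathcal P$ be a mixture of distributions from Definition~\ref{def:model} with a common planted partition. If $G_0$ is drawn from a distribution $\mathcal G$ with $D_{KL}(\mathcal G\,\|\,\mathcal P)\le\lambda N$, then the algorithm of Theorem~\ref{thm:list} fails with probability at most $\lambda/\eps+o(1)$.
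\item Let the adversary receive an arbitrary message of $\lfloor\eps N\rfloor$ bits about a graph sampled from $\SBM(n,k,a,b)$. It then forms $G_0$ by naming a set of inside pairs to be added and, if $k=2$, a set of cross pairs to be erased. The algorithm fails with probability at most $(2/e)^{\eps N}$.
\end{enumerate}
\end{theorem}

The adversary of \citet{MPW16} can be run with $N$ bits, so the second part has the right order of magnitude (see Appendix~\ref{sec:lb}).

Our results have two limitations. They concern weak recovery: the constants $\eps$ and $\delta$ are very small, and we do not obtain the optimal accuracy. Also, for $k\ge3$ we do not allow the cross probabilities to decrease. That restriction is used only in Lemma~\ref{lem:positive}, and we do not know whether it is needed.

\paragraph{Related Work}
The closest work on our model is that of \citet{BJK24}. They show that spectral bisection recovers two communities exactly in the nonhomogeneous SBM, when the degrees are at least logarithmic and the inside probabilities obey an upper bound. The strongest result on outliers at the threshold is due to \citet{HHMRS26}, who attain the optimal accuracy for two communities with a small fraction of corrupted edges. Section~\ref{sec:prior} discusses other work.

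\subsection{Techniques}

The input is a random graph together with an unknown graph $H$ that lies inside the communities. Some parts of $H$, such as hubs and short cycles, are easy to see, and we remove them first. What remains has bounded degree and large girth, and its edges may be locally indistinguishable from the random ones. We build a matrix $T$ that counts paths of a constant length $\ell$, with weights that limit the total weight through each vertex. There are two difficulties.

The first is that $H$ could cancel the signal in $T$. We show that it cannot (Section~\ref{sec:structure}). Either some local statistic of a vertex is already correlated with its community, or the endpoints of every kind of path are at least as correlated as in the exact model. In the second case, a community vector $x_i$ has a large projection on the \emph{outlier space} of $T$. This is the span of the eigenvectors whose eigenvalues are too large to occur on a tree.

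The second and main difficulty is that the outlier space can have unbounded dimension. Think of $H$ as a union of many large expanders, or as a sparse geometric graph in high dimension. Its eigenvectors can be spread over the whole graph and can have larger eigenvalues than the signal. Deleting a few vertices does not remove them.

We turn these eigenvectors to our advantage (Section~\ref{sec:spectral}). The value of an outlier vector at a vertex $u$ is a sum of contributions from distant branches of the tree around $u$. We prove that, if there are many orthogonal outlier vectors, two branches separated by a random edge contribute nearly orthogonal vectors. But orthogonal contributions cannot add up to an outlier. So there are many long paths whose two end branches are correlated, and almost none of them contains a cross edge. Thus either the outlier space gives a short list of candidates, or it reveals large groups of vertices that lie in one community. Merging such groups makes the signal-to-noise ratio as large as we like, and then a semidefinite program finishes the job (Section~\ref{sec:groups}).

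Several ingredients come from earlier work. Path-counting matrices go back to \citet{Mas14}, and their constant-length versions were used for robustness by \citet{BMR21}, \citet{DdNS21} and \citet{MRW24}. Our bound on trees is a weighted form of the inequality of \citet{Haa79}. The path weights follow a standard doubling rule for packing problems, in the spirit of \citet{LN93}. Splitting the random edges into informative and uniform ones is the usual percolation view of broadcasting on trees \citep[see][]{EKPS00}. The analysis of the semidefinite program follows \citet{GV16} and \citet{MMV16}. As in \citet{CRV15}, we reserve part of the edges for the last step. An adaptive adversary can destroy the independence that such splitting provides, as \citet{HHMRS26} point out. We restore it by showing that the groups we find are close to members of a small family that does not depend on the reserved edges.

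\paragraph{Organization}
Section~\ref{sec:prior} reviews prior work, and Section~\ref{sec:prelim} sets up notation. In Section~\ref{sec:structure}, we analyze the path matrix. Sections~\ref{sec:groups}, \ref{sec:cleaning} and~\ref{sec:spectral} present the three parts of the algorithm, and Theorems~\ref{thm:main} and~\ref{thm:list} are proved at the end of Section~\ref{sec:spectral}. We prove Theorem~\ref{thm:KL} in Section~\ref{sec:KL}. The appendices contain probabilistic estimates and a discussion of lower bounds.

\section{Overview of Prior Work}\label{sec:prior}

\paragraph{Stochastic Block Models}
\citet{DKMZ11} predicted that \eqref{eq:KS} is the threshold for efficient weak recovery. For two communities, \citet{MNS15} proved impossibility below it, and \citet{Mas14} and \citet{MNS18} gave algorithms above it. Algorithms for more communities are due to \citet{BLM15} and \citet{AS18}. There is evidence from low-degree polynomials that no efficient algorithm succeeds below the threshold for constant $k$ \citep{HS17,DHSS25}.

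\paragraph{Semirandom models}
\citet{FK01} studied the monotone adversary for graph bisection and showed that semidefinite programs withstand it in exact recovery. For constant degrees, \citet{MMV16} and \citet{MPW16} proved the corresponding statement for partial recovery at a large signal-to-noise ratio. \citet{LM22} obtained nearly optimal error rates in that regime, with corrupted vertices as well. \citet{Moi21} surveys the area. \citet{MMV12,MMV14} allow arbitrary graphs inside the clusters and approximate Balanced Cut within a constant factor, up to an additive term that is superlinear in $N$.

\paragraph{Handling Modeling Errors}
\citet{MS16} showed that a semidefinite program robustly detects communities close to the threshold when the degree is large. \citet{SM19} and \citet{ABRS20} gave spectral methods that reach the threshold and resist perturbations of sublinear size. \citet{BMR21} reached it for detection with a linear number of outlier edges. Weak recovery with that many outliers was achieved by \citet{DdNS21} for two communities and by \citet{MRW24} for general block models. \citet{DdHS23} handled corrupted vertices at the threshold, and \citet{DHLSS25} obtained optimal error rates for many communities further above it.

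\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

All graphs are on $V$, and we identify them with their edge sets. We fix an order on $V$. For $S\subset V$, the graph $G-S$ is $G$ without the edges that meet $S$. Paths are simple and directed, and their length is the number of edges. We write $\Ball(u,r)$ for the set of vertices within distance $r$ of $u$, and $e_u$ for a standard basis vector. For matrices, $\|\cdot\|$ is the operator norm and $\|\cdot\|_F$ is the Frobenius norm. Let
$$\chi(u,v)=\frac{k}{k-1}\sum_i x_i(u)x_i(v).$$
This equals $1$ on inside pairs and $-1/(k-1)$ on cross pairs.

An event holds \emph{with overwhelming probability} if it fails with probability at most $e^{-cN}$ for large $n$. Here and in all $o(\cdot)$ terms, the bounds are uniform over the choices of the adversary. As usual, we ignore the polynomially small numerical errors made in computing eigenvectors and solving semidefinite programs.

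\subsection{Splitting the Graph}\label{sec:split}

Fix $\tau\in(0,1)$ with $(1-\tau)(a-b)^2>a+(k-1)b$, and let
$$\mu=(1-\tau)(a-b),\qquad b_1=(1-\tau)b,\qquad d=\mu+kb_1,\qquad \theta=\mu/d .$$
Then $\mu^2>d\ge\mu$, so $\mu>1$.

The algorithm puts each edge of $G$ into $E_1$ with probability $1-\tau$, and into $E_2$ otherwise. It then copies each edge of $E_1$ to $E_2$ with probability $\tau a/n$. We toss these coins for all pairs. The same coins applied to $G_0$ give sets $E_1^\circ$ and $E_2^\circ$, which agree with $E_1$ and $E_2$ on pairs that avoid $Z$.

We can write $E_1^\circ=H\cup F\cup B$, where $H,F,B$ are independent graphs with independent edges:
\begin{itemize}
\item $F$ contains each inside pair with probability $\mu/n$, and no cross pairs;
\item $B$ contains each inside pair with probability $b_1/n$, and each cross pair with probability $(1-\tau)p_{uv}$;
\item $H$ contains only inside pairs and makes up the remaining probability.
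\end{itemize}
From now on we condition on $H$. So $H$ is an arbitrary fixed graph without cross edges.

Given $(H,F,B)$, the edges of $E_2^\circ$ are independent. A pair is present with probability $\tau a/n$ if it lies in $E_1^\circ$, and with probability $\tau p_{uv}/(1-(1-\tau)p_{uv})$ otherwise. So inside pairs have probability at least $\tau a/n$, and cross pairs outside $B$ have probability at most $\tau b/n+O(1/n^2)$.

\subsection{Clean Graphs and Constants}\label{sec:constants}

We use a path length $\ell$, two degree bounds $K$ and $K_1$, a girth bound $L$, and small numbers $\omega,\zeta,\eps$. They are fixed in the order
$$\ell,\quad K,\quad\text{the constants introduced in Sections~\ref{sec:structure} and~\ref{sec:spectral}},\quad L,\quad\omega,\quad\zeta,\quad K_1,\quad\eps .$$
Each is taken large enough ($\ell,K,L,K_1$) or small enough ($\omega,\zeta,\eps$) in terms of the earlier ones. The letter $C$ denotes constants that depend only on $a,b,k,\ell,K$.

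\begin{definition}\label{def:clean}
A set $S\subset V$ is \emph{admissible} if $|S|\le2\zeta N$ and all degrees in $H-S$ are less than $K_1$. Let $H_S$ be $H-S$ without the edges that lie on its cycles of length at most $L$, and let
$$G_S=H_S\cup F\cup B.$$
A graph $G_c$ is \emph{clean} if its girth exceeds $L$ and it differs from $G_S$ in at most $\omega N$ edges for some admissible $S$.
\end{definition}

There are at most $e^{2\zeta\ln(e/2\zeta)N}$ admissible sets. Suppose that an event fails with probability at most $e^{-cN}$ for each fixed $S$, where $c$ does not depend on $\zeta$ or $K_1$. Then, with overwhelming probability, it holds for all admissible $S$ at once.

A vertex is \emph{heavy} if its degree exceeds $K$. The graph $\trim(G)$ is $G$ without the edges at heavy vertices. Changing one edge of $G$ changes at most $2K+1$ edges of $\trim(G)$.

\section{Structure of the Path Matrix}\label{sec:structure}

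In this section, we define the path matrix and show that its large eigenvalues carry information about the communities. Let
$$\Lambda=d^\ell,\qquad h=(\ell+1)\sqrt{2\Lambda},\qquad J=\lceil\log_2((\ell+1)K^\ell)\rceil,\qquad r=(J+1)\ell+2 .$$
Given weights $\nu(P)$ on the paths of length $\ell$, the \emph{load} of a vertex is the total weight of the paths that contain it. A vertex is \emph{saturated} if its load is at least $\Lambda$.

\begin{algo}{Path Matrix}
\textbf{Input:} a graph $\Gamma$ of maximum degree at most $K$.
\begin{enumerate}
\item Give every path $P$ of length $\ell$ the weight $\nu(P)=2^{-J}$.
\item Repeat $J$ times: simultaneously double the weights of all paths that contain no saturated vertex.
\item Return $T=T(\Gamma)$, where $T(u,v)$ is the total weight of the paths from $u$ to $v$.
\end{enumerate}
\end{algo}

The initial loads are at most $1$. So at the end all loads are at most $2\Lambda$, all weights are at most $1$, and every path of weight less than $1$ contains a saturated vertex. The matrix $T$ is symmetric and nonnegative, and its row sums are at most $2\Lambda$. The weight of $P$ depends only on the part of $\Gamma$ within distance $J\ell$ of $P$. Hence row $u$ of $T$ depends only on $\Ball(u,r)$, and changing one edge changes at most $C$ rows.

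\begin{lemma}\label{lem:tree}
If the girth of $\Gamma$ exceeds $2j\ell+1$, then $\|T^je_u\|\le h^j$ for all $u$.
\end{lemma}
\begin{proof}
Only paths inside the tree $\Ball(u,j\ell)$ contribute to $T^je_u$. So it suffices to show that the matrix of these paths has norm at most $h$. Root the tree at $u$. The \emph{apex} of a path $(v_0,\dots,v_\ell)$ is its vertex closest to the root. Write the matrix as $T_0+\dots+T_\ell$, where $T_i$ collects the paths with apex $v_i$.

In $T_i$, the paths with apex $w$ start $i$ levels below $w$ and end $\ell-i$ levels below $w$. Different vertices $w$ therefore give blocks with disjoint rows and disjoint columns. Each entry of a block comes from at most one path, so the block has squared Frobenius norm at most $\sum_{P\ni w}\nu(P)^2\le2\Lambda$. Thus $\|T_i\|\le\sqrt{2\Lambda}$.
\end{proof}

The next lemma is proved in Appendix~\ref{sec:conc}.

\begin{lemma}\label{lem:Fpaths}
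There is $c_0\in(0,1/2)$, depending only on $\mu$, such that the following holds for every $\ell$ and $\gamma_0=c_0/(\ell+1)^2$. With overwhelming probability, every set of at most $3\gamma_0N$ vertices is avoided by at least $\mu^\ell N/2$ paths of length $\ell$ in $F$.
\end{lemma}

Since $\mu>\sqrt d$, we can fix $\ell$ so that
\begin{equation}\label{eq:ell}
\frac{\gamma_0\mu^\ell}{\ell+1}-1\ge5h .
\end{equation}
This is where the Kesten--Stigum condition enters. Let $\kappa=h/(16k\Lambda)$. Note that $\kappa<1$.

We now describe the local statistics. For a vertex $v$ of an arbitrary graph and a set $X$ of its neighbors, define $\type_j(v,X)$ recursively. There is only one value of $\type_0$. If $v$ has more than $K$ neighbors outside $X$, then $\type_{j+1}(v,X)=\bot$. Otherwise $\type_{j+1}(v,X)$ is the multiset of the values $\type_j(w,\{v\})$ over the neighbors $w\notin X$.

The \emph{type} of a path $(v_0,\dots,v_j)$ is $\bt=(t_0,\dots,t_j)$, where $t_i=\type_r(v_i,X_i)$ and $X_i$ is the set of neighbors of $v_i$ along the path. A type is \emph{light} if no $t_i$ is $\bot$. There are at most $C$ light types with $0\le j\le\ell$. For each of them, let
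$$f_\bt(v)=(K+2)^{-\ell}\cdot\#\{\text{paths of type $\bt$ that start at $v$}\}\in[0,1].$$

\begin{theorem}\label{thm:structure}
There is $\delta_0>0$ such that, with overwhelming probability, the following holds for every clean graph $G_c$ with at most $\gamma_0N$ heavy vertices. Let $T=T(\trim(G_c))$, and let $\Pi$ be the projection on the span of the eigenvectors of $T$ with eigenvalues at least $4h$. Then either some function $f_\bt$ of $G_c$ is $\delta_0$-biased, or $\|\Pi x_i\|^2\ge4\kappa N$ for some $i$.
\end{theorem}

We need a formula for the expected number of paths of a given type in $G_S$. Fix an admissible $S$. A \emph{colored walk} is a sequence of vertices $v_0,\dots,v_j$, not necessarily distinct, with a color $\mathsf H$, $\mathsf F$ or $\mathsf B$ on each step. Steps of color $\mathsf H$ must follow edges of $H_S$, and two consecutive $\mathsf H$-steps may not use the same edge.

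A step from $u$ to $v$ has weight $1$, $\Pr(uv\in F)$ or $\Pr(uv\in B)$, according to its color. For $u=v$, the last two weights are $\mu/n$ and $b_1/n$. The \emph{$\bt$-weight} of the walk is the product of its step weights times
$$\prod_{i=0}^j\Pr\big(\type_r(v_i,X_i^{\mathsf H})=t_i\text{ in }G_S\big),$$
where $X_i^{\mathsf H}$ consists of those of $v_{i-1},v_{i+1}$ that are joined to $v_i$ by an $\mathsf H$-step. Let $W_\bt(u,v)$ be the total $\bt$-weight of the colored walks from $u$ to $v$.

These weights \emph{factor} at every step that is not an $\mathsf H$-step. That is, the weight of the walk is the weight of that step times the weights of the two walks on either side, each taken with its own part of $\bt$. We prove the next lemma in Appendix~\ref{sec:walks}.

\begin{lemma}\label{lem:walks}
Let $\bt$ be a light type and $g:V\times V\to[-1,1]$. The expected sum of $g(v_0,v_j)$ over the paths of type $\bt$ in $G_S$ is $\sum_{u,v}W_\bt(u,v)g(u,v)+o(N)$. The expected number of these paths that lie in $F$ is, up to $o(N)$, the total $\bt$-weight of the walks whose steps all have color $\mathsf F$.
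\end{lemma}

The following lemma says that oblivious errors cannot cancel the signal.

\begin{lemma}\label{lem:positive}
There is $\delta_0>0$ such that, with overwhelming probability, the following holds for every clean graph $G_c$ in which no $f_\bt$ is $\delta_0$-biased. The path weights in $\trim(G_c)$ satisfy
$$\sum_{u,v}T(u,v)\chi(u,v)\ \ge\ \max\Big(\theta^\ell\sum_P\nu(P),\ \sum_{P\subset F}\nu(P)\Big)-N .$$
\end{lemma}
\begin{proof}
For a light type $\bt$, consider the sum over all paths $P=(v_0,\dots,v_j)$ of type $\bt$ of one of the quantities $1$, $\chi(v_0,v_j)$, $x_i(v_0)$, $\one[P\subset F]$. Changing one edge changes such a sum by at most $C$. Indeed, to compute a light type we list the neighbors only of vertices of degree at most $K+2$. So an affected path lies within distance $r+\ell$ of an endpoint of the edge in the subgraph induced by the vertices of degree at most $K+3$.

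By Fact~\ref{fact:lip}, with overwhelming probability all these sums in all graphs $G_S$ are within $\delta_0N$ of their means. Let $S$ be the set that witnesses that $G_c$ is clean. As $\omega\le\delta_0$, the sums in $G_c$ are within $C\delta_0N$ of the means for $G_S$. No $f_\bt$ is biased, and the reverse of a light type is light. So Lemma~\ref{lem:walks} gives, for all light $\bt$ and all $i$,
\begin{equation}\label{eq:balance}
\Big|\sum_{u,v}W_\bt(u,v)x_i(u)\Big|\le C\delta_0N,\qquad
\Big|\sum_{u,v}W_\bt(u,v)x_i(v)\Big|\le C\delta_0N .
\end{equation}

Fix a light type $\bt$ of length $\ell$. Let $n_j$ be the total $\bt$-weight of the walks whose first $j$ steps have color $\mathsf H$ or $\mathsf F$. We claim that
\begin{equation}\label{eq:twoclaims}
\sum_{u,v}W_\bt(u,v)\chi(u,v)\ge n_\ell-C\delta_0N
\qquad\text{and}\qquad
n_\ell\ge\theta^\ell n_0-C\delta_0N .
\end{equation}
In a walk of nonzero weight, every vertex has at most $K+2$ neighbors in $H_S$. So each family of walks below has total absolute weight at most $CN$.

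For the first claim, split each $\mathsf B$-step into a $\mathsf U$-step of weight $b_1/n$ and a $\mathsf D$-step of weight $\Pr(uv\in B)-b_1/n$. Consider the walks whose first $\mathsf U$-step is step $j$. Expand $\chi$ in terms of the vectors $x_i$, and factor at step $j$. Since the weight of that step does not depend on its endpoints, these walks contribute
$$\frac{k}{k-1}\cdot\frac{b_1}{n}\sum_i\Big(\sum_{\text{left parts}}\text{weight}\cdot x_i(v_0)\Big)\Big(\sum_{u,v}W_{(t_j,\dots,t_\ell)}(u,v)x_i(v)\Big).$$
By \eqref{eq:balance}, this is at most $C\delta_0N$ in absolute value.

Now consider the walks without $\mathsf U$-steps. Those without $\mathsf D$-steps stay in one community and contribute exactly $n_\ell$. If $k\ge3$, all $\mathsf D$-steps have weight zero. If $k=2$, a $\mathsf D$-step of nonzero weight has negative weight and changes the community. The sign of the weight of the walk then equals $\chi(v_0,v_\ell)$, so its contribution is nonnegative. This proves the first claim.

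For the second claim, fix $j\ge1$. Let $\lambda_i$ be the total $(t_0,\dots,t_{j-1})$-weight of the walks with colors $\mathsf H,\mathsf F$ that end in $V_i^*$. Let $\rho_i$ be the total $(t_j,\dots,t_\ell)$-weight of all colored walks that start in $V_i^*$. Put $\lambda=\sum_i\lambda_i$ and $\rho=\sum_i\rho_i$. By \eqref{eq:balance}, $\rho_i\ge\rho/k-C\delta_0N$. Giving step $j$ the color $\mathsf B$ or the color $\mathsf F$, we get
$$n_{j-1}-n_j\le\frac{b_1}{n}\lambda\rho,\qquad
n_j\ge\frac{\mu}{n}\sum_i\lambda_i\rho_i\ge\frac{\mu}{kn}\lambda\rho-C\delta_0N .$$
Hence $n_{j-1}\le(1+kb_1/\mu)n_j+C\delta_0N=n_j/\theta+C\delta_0N$. The second claim follows by induction.

The number $n_\ell$ is also at least the weight of the walks whose steps all have color $\mathsf F$. We now transfer \eqref{eq:twoclaims} back to $G_c$. Up to an error $C\delta_0N$, the sum of $\chi(v_0,v_\ell)$ over the paths of type $\bt$ is at least $\theta^\ell$ times their number. Up to the same error, it is at least the number of them that lie in $F$.

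Every path of $\trim(G_c)$ has a light type in $G_c$. Since $G_c$ has large girth, the type of a path determines whether the path survives trimming and, if so, its weight $\nu(P)\in[0,1]$. Multiply the inequalities for each type by this weight and add them up. For small $\delta_0$, the total error is at most $N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Assume that no $f_\bt$ is $\delta_0$-biased. If at least $\gamma_0N$ vertices are saturated, then $(\ell+1)\sum_P\nu(P)\ge\gamma_0N\Lambda$. In this case $\theta^\ell\sum_P\nu(P)\ge\gamma_0\mu^\ell N/(\ell+1)$.

Otherwise, consider the saturated vertices, the heavy vertices, and the endpoints of the edges in which $G_c$ and $G_S$ differ. There are at most $3\gamma_0N$ of them. A path in $F$ that avoids them lies in $\trim(G_c)$ and has weight $1$. By Lemma~\ref{lem:Fpaths}, $\sum_{P\subset F}\nu(P)\ge\mu^\ell N/2$.

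In both cases, Lemma~\ref{lem:positive} and \eqref{eq:ell} give $\sum_{u,v}T(u,v)\chi(u,v)\ge5hN$. Since $\sum_i\|x_i\|^2=N(k-1)/k$, some $x_i$ satisfies
$$5h\|x_i\|^2\le\ip{x_i,Tx_i}\le4h\|x_i\|^2+2\Lambda\|\Pi x_i\|^2 .$$
As $\|x_i\|^2\ge N/(2k)$, we get $\|\Pi x_i\|^2\ge hN/(4k\Lambda)=4\kappa N$.
\end{proof}

\section{Recovery from Groups}\label{sec:groups}

In this section, we show how to find a biased function once we know large groups of vertices that mostly lie in one community. This is the only step that uses $E_2$.

\begin{definition}\label{def:good}
A \emph{grouping} is a map $\pi:U\to V$ with $U\subset V$. The vertices in $\pi(U)$ are its \emph{anchors}. A \emph{catalog} is a random family of groupings that is independent of $E_2^\circ$ given $(H,F,B)$. Given a catalog of size at most $e^{\beta N}$, we call $\pi$ \emph{$(\gamma,\beta)$-good} if
\begin{enumerate}
\item[(G1)] $|U|\ge\gamma N$;
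\item[(G2)] there are at most $\beta N$ anchors;
\item[(G3)] at most $\beta N$ vertices $u\in U$ lie in a different community from $\pi(u)$;
\item[(G4)] $\pi$ differs from some member of the catalog, in domain or in value, at no more than $\beta N$ vertices.
\end{enumerate}
\end{definition}

Let $q=\tau(a+b)/(2n)$. We use a semidefinite program with a unit vector $\bar w$ for each anchor $w$ and a number $\xi_u$ for each $u\in U$. The variables $\xi_u$ allow it to ignore the edges at a few vertices. Write $Y_{uv}=1-\ip{\overline{\pi(u)},\overline{\pi(v)}}$. All sums below are over unordered pairs in $U$.
\begin{align*}
\min\quad&\sum_{uv\in E_2}\max(0,\,Y_{uv}-\xi_u-\xi_v)-q\sum_{uv}Y_{uv}\\
\text{s.t.}\quad&\|\bar w\|^2=1,\quad\ip{\bar w,\bar w'}\ge0\qquad\text{for all anchors }w,w',\\
&0\le\xi_u\le1,\quad\textstyle\sum_u\xi_u\le2\beta N .
\end{align*}

\begin{algo}{Group Algorithm}
\textbf{Input:} the graph $E_2$, a grouping $\pi$, and parameters $\gamma,\beta$.
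\begin{enumerate}
\item Solve the semidefinite program. For $u\in U$, let $f_u(v)=1-Y_{uv}$ on $U$ and $f_u(v)=0$ outside $U$.
\item Let $\rho=\gamma/(100k^2)$. Return the $f_u$ that maximizes the number of $v\in U$ with $\|f_u-f_v\|_1\le2\rho N$.
\end{enumerate}
\end{algo}

\begin{theorem}\label{thm:groups}
For every $\gamma>0$ there is $\beta=\beta(\gamma)>0$, depending only on $\gamma,a,b,k$, with the following property. Fix a catalog of size at most $e^{\beta N}$. With overwhelming probability, for every corruption of at most $\beta N$ vertices and every $(\gamma,\beta)$-good grouping, the Group Algorithm returns a $\gamma/(5k^2)$-biased function.
\end{theorem}
\begin{proof}
We write $o_\beta$ for quantities that tend to $0$ as $\beta\to0$, for large $n$. Condition on $(H,F,B)$ and on the catalog. We may assume that $|B|=O(N)$.

Delete inside edges of $E_2^\circ$ independently, so that each inside pair is present with probability exactly $\tau a/n$. Call the resulting graph $E^*$, and let $q_{uv}=O(1/n)$ be its edge probabilities. By Section~\ref{sec:split}, the sum of $\max(0,q_{uv}-\tau b/n)$ over all cross pairs is $O(1)$. By Lemma~\ref{lem:sparse}, we may assume that any $3\beta N$ vertices meet only $o_\beta N$ edges of $E^*$.

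Let $\Delta_{uv}=\one[uv\in E^*]-q_{uv}$. We claim that, with overwhelming probability, every good grouping and every choice of unit vectors satisfy
\begin{equation}\label{eq:noise}
\Big|\sum_{uv}\Delta_{uv}Y_{uv}\Big|\le o_\beta N .
\end{equation}
Take a member $\pi'$ of the catalog with at most $2\beta N$ anchors, and two sign vectors $\sigma,\sigma'$ on its anchors. By Fact~\ref{fact:lip}, the sum $\sum_{u\ne v}\Delta_{uv}\sigma_{\pi'(u)}\sigma'_{\pi'(v)}$ over the domain of $\pi'$ exceeds $\beta^{1/4}N$ in absolute value with probability at most $2e^{-\Omega(\sqrt\beta N)}$. There are at most $e^{\beta N}2^{4\beta N}$ triples $(\pi',\sigma,\sigma')$, so for small $\beta$ we can take a union bound.

The Grothendieck inequality says that replacing signs by unit vectors increases the maximum of a bilinear form by a factor of at most $2$. Using it, and the case $\sigma=\sigma'=\one$, we get \eqref{eq:noise} for $\pi'$. A good grouping differs from such a $\pi'$ at no more than $\beta N$ vertices. We give arbitrary unit vectors to the extra anchors of $\pi'$, and then the two sums differ by $o_\beta N$. This proves the claim.

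Let $Z'$ consist of $Z\cap U$ and the vertices counted in (G3). Consider the feasible solution that gives the $i$-th basis vector to the anchors in $V_i^*$ and has $\xi=\one_{Z'}$. Denote its values by $Y^*_{uv}$. On pairs that avoid $Z'$, the value $Y^*_{uv}$ is the indicator $I_{uv}$ that $uv$ is a cross pair. So this solution costs at most $\sum_{uv}(\one[uv\in E^*]-q)Y_{uv}^*$.

The graph $E_2$ contains $E^*-Z$. Also, $\sum_u\xi_u\deg_{E^*}(u)=o_\beta N$ for every feasible $\xi$. So the optimal solution costs at least $\sum_{uv}(\one[uv\in E^*]-q)Y_{uv}-o_\beta N$. Compare the two costs, apply \eqref{eq:noise} to both, and replace $Y^*$ by $I$ at a cost of $O(\beta N)$. We obtain
$$\sum_{uv}(q_{uv}-q)(Y_{uv}-I_{uv})\le o_\beta N .$$
Since $0\le Y_{uv}\le1$, the left side is at least $\frac{\tau(a-b)}{2n}\sum_{uv}|Y_{uv}-I_{uv}|-O(1)$. Hence $\sum_{uv}|Y_{uv}-I_{uv}|\le o_\beta N^2$.

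Call $u\in U\cap V_i^*$ \emph{accurate} if $\|f_u-\one_{U\cap V_i^*}\|_1\le\rho N$. For small $\beta$, all but $\rho N$ vertices of $U$ are accurate. Some community contains $\gamma N/k$ vertices of $U$, so the maximum in step 2 is at least $(\gamma/k-\rho)N$. The returned function $f$ is therefore within $2\rho N$ of $f_v$ for at least $(\gamma/k-2\rho)N$ accurate vertices $v$. At least $\gamma N/(2k^2)$ of them lie in one community $V_i^*$. Then $\|f-\one_{U\cap V_i^*}\|_1\le3\rho N$, and
$$\ip{f,x_i}\ge\Big(1-\frac1k\Big)\frac{\gamma N}{2k^2}-3\rho N\ge\frac{\gamma N}{5k^2}.$$
\end{proof}

From now on, \emph{$\gamma$-good} means $(\gamma,\beta(\gamma))$-good.

\section{Cleaning Algorithm}\label{sec:cleaning}

In this section, we remove the visible part of the errors. We obtain either a clean graph or a good grouping.

\begin{algo}{Cleaning Algorithm}
\textbf{Input:} the graph $E_1$.\quad\textbf{Output:} a graph $G_c$ and groupings $\pi_1,\pi_2$.
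\begin{enumerate}
\item Scan the vertices in order. If $v$ is uncovered and has at least $K_1$ uncovered neighbors, form a star from $v$ and the first $K_1$ of them, and mark its vertices as covered. Let $R$ be the final set of covered vertices. Let $\pi_1$ map each vertex of $R$ to the center of its star.
\item Let $G_c$ be $E_1-R$ without the edges that lie on its cycles of length at most $L$.
\item Choose $\lceil N/K\rceil$ anchors one at a time. Each time, take a vertex adjacent in $G_c$ to the largest number of heavy vertices that have no adjacent anchor yet. Let $\pi_2$ map every vertex with an adjacent anchor to the first such anchor in the order on $V$.
\end{enumerate}
\end{algo}

\begin{theorem}\label{thm:cleaning}
There are catalogs for which, with overwhelming probability, at least one of the following holds: $\pi_1$ is $\zeta$-good; $\pi_2$ is $(\gamma_0/2)$-good; $G_c$ is clean and has at most $\gamma_0N$ heavy vertices.
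\end{theorem}
\begin{proof}
Suppose first that $|R|\ge\zeta N$. There are at most $N/K_1$ centers, so (G1) and (G2) hold for $\pi_1$. Let $S'$ consist of $Z$ and the vertices of all stars that meet $Z$. Then $|S'|\le(K_1+1)\eps N$. A leaf outside $S'$ that is not in the community of its center is joined to that center by an edge of $B$. So (G3) follows from Lemma~\ref{lem:sparse}, for large $K_1$ and small $\eps$.

Now run step 1 on the graph $E_1-S'=E_1^\circ-S'$. By induction over the scan, it forms exactly those stars of the original run that avoid $Z$. Indeed, a vertex that formed no star has no more uncovered neighbors than before, and a center outside $S'$ still has the same first $K_1$ of them. As the catalog, take the results of step 1 on $E_1^\circ-S'$ for all sets $S'$ of size at most $(K_1+1)\eps N$. For small $\eps$, it is small enough, and (G4) holds.

Suppose next that $|R|<\zeta N$. We show that $G_c$ is clean. All degrees in $E_1-R$ are less than $K_1$, so $S=R\cup Z$ is admissible. At most $K_1\eps N$ edges of $G_c$ meet $S$. By Lemma~\ref{lem:sparse}, at most $\omega N/2$ edges of $G_S$ meet $S$.

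Consider the edges that avoid $S$. We have $E_1-S=(H\cup F\cup B)-S$, and each short cycle of $H-S$ is a cycle of $E_1-R$. So every such edge of $G_c$ lies in $G_S$. Conversely, such an edge of $G_S$ is missing from $G_c$ only if it lies on a cycle of length at most $L$ in $E_1-R$ that meets $Z$ or uses an edge of $F\cup B$. By Lemma~\ref{lem:cycles}, all these cycles meet one set of at most $(L+1)\eps N$ vertices. So they contain at most $(L+1)K_1^{L+2}\eps N$ edges in total. For small $\eps$, the graphs $G_c$ and $G_S$ differ in at most $\omega N$ edges.

Finally, suppose that $G_c$ is clean but has more than $\gamma_0N$ heavy vertices. By averaging, each new anchor in step 3 is adjacent to at least a $K/N$ fraction of the heavy vertices that have no adjacent anchor yet. So the domain of $\pi_2$ contains at least half of the heavy vertices, and (G1) holds. Property (G2) holds for large $K$. A cross edge from $u$ to $\pi_2(u)$ is either an edge of $B$ at an anchor or one of at most $\omega N$ edges outside $G_S$. So (G3) follows from Lemma~\ref{lem:sparse}.

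For the catalog, take every admissible $S$ and every set of at most $\lceil N/K\rceil$ anchors, and map each vertex to its first adjacent anchor in $G_S$. This catalog is small enough when $K$ is large and $\zeta$ is small. One of its members differs from $\pi_2$ at no more than $2\omega N$ vertices, which gives (G4).
\end{proof}

\section{Spectral Algorithm}\label{sec:spectral}

In this section, we handle clean graphs. Let $G_c$ be clean, with witness $S$. Put
$$\Gamma=\trim(G_c),\qquad\Gamma_S=\trim(G_S),\qquad M=T(\Gamma)/(4h).$$
The graphs $\Gamma$ and $\Gamma_S$ differ in at most $C\omega N$ edges. Distances and balls refer to $\Gamma$ unless we say otherwise. The projection $\Pi$ is as in Theorem~\ref{thm:structure}. On its range, $M$ is invertible and $\|M^{-1}\|\le1$; we apply negative powers of $M$ only there.

The algorithm has integer parameters $s_0,s,m,D$, chosen in this order, with $m\ell\ge s_0+s$. Since $L$ is chosen later, all balls of $\Gamma$ that we use are trees, and Lemma~\ref{lem:tree} gives
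\begin{equation}\label{eq:decay}
\|M^je_u\|\le4^{-j}\qquad\text{for }0\le j\le m .
\end{equation}

\subsection{The Algorithm}

We use the algorithm of \citet{Nes98}. Given a positive semidefinite matrix $A$, it outputs in polynomial time a random $\sigma\in\{\pm1\}^V$ with $\E\ip{\sigma,A\sigma}\ge\frac2\pi\max_{x\in[-1,1]^V}\ip{x,Ax}$. With overwhelming probability, the best of $N$ runs attains half of the maximum.

Let $z$ be an $N\times D$ matrix with columns in the range of $\Pi$, and let $y=M^{-m}z$. We denote their rows by $z(u),y(u)\in\R^D$. Root the tree $\Ball(u,m\ell)$ at $u$, and let $A_{u,v}$ consist of $v$ and its descendants. The \emph{contribution of the branch $v$ to $u$} is
$$z_{u,v}=\sum_{p\in A_{u,v}}M^m(u,p)\,y(p).$$
Note that $z_{u,u}=z(u)$. A \emph{test} is a pair $(u,w)$ with $\dist(u,w)=s_0+s$. Let $v$ be the ancestor of $w$ at distance $s_0$ from $u$. The \emph{segment} of the test is the path from $v$ to $w$, and its \emph{score} is
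\begin{equation}\label{eq:score}
\psi(u,w)=\ip{z_{u,w},\,z(u)-z_{u,v}}
=\sum_{p\in A_{u,w}}\ \sum_{p'\notin A_{u,v}}M^m(u,p)\,M^m(u,p')\,\ip{y(p),y(p')} .
\end{equation}
Every edge of the segment separates $p$ from $p'$ in the tree. Let $\psi_0=\kappa^2/(16K^{s_0+s})$.

\begin{algo}{Spectral Algorithm}
\textbf{Input:} the graph $G_c$.\quad\textbf{Output:} a list of functions and a grouping $\pi_3$.
\begin{enumerate}
\item Put all functions $f_\bt$ on the list.
\item Let $\Pi_0=\Pi$. For $j=1,\dots,D$, do the following, and stop the algorithm if $\Pi_{j-1}=0$. Find $\sigma_j\in\{\pm1\}^V$ with $\|\Pi_{j-1}\sigma_j\|^2\ge\frac12\max_{x\in[-1,1]^V}\|\Pi_{j-1}x\|^2$. Set
$$z_j=\Pi_{j-1}\sigma_j,\qquad\Pi_j=\Pi_{j-1}-z_jz_j^{\top}/\|z_j\|^2 .$$
Put the vector $\sqrt{\kappa N/(2D)}\,z_j/\|z_j\|$ on the list, with its entries clipped to $[-1,1]$.
\item Let $z$ have the columns $z_j/\sqrt D$. Draw independent thresholds $\vartheta_{u,w}$, uniform in $[\psi_0,2\psi_0]$, for all ordered pairs. Let $\Phi$ be the union of the segments of the tests with $\psi(u,w)\ge\vartheta_{u,w}$.
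\item As anchors, take a maximal set of non-isolated vertices of $\Phi$ at pairwise $\Phi$-distance more than $2s$. Let $\pi_3$ map each vertex to the first anchor within $\Phi$-distance $2s$, if there is one.
\end{enumerate}
\end{algo}

\begin{theorem}\label{thm:spectral}
Let $\gamma_1=\kappa^2/(8K^{s_0})$. There are parameters $s_0,s,m,D$ and a catalog such that the following holds with overwhelming probability. If $G_c$ is clean and has at most $\gamma_0N$ heavy vertices, then either the list contains a $\min(\delta_0,\kappa/(2D))$-biased function, or $\pi_3$ is $\gamma_1$-good.
\end{theorem}

\begin{lemma}\label{lem:greedy}
Suppose that $\|\Pi x_i\|^2\ge4\kappa N$. Then either step 2 lists a $\kappa/(2D)$-biased function, or the algorithm reaches step 3 and
\begin{equation}\label{eq:spread}
\|z\|^2\le N/D,\qquad\#\{u:\|z(u)\|\ge\kappa/2\}\ge\kappa^2N/4 .
\end{equation}
\end{lemma}
\begin{proof}
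The vectors $z_j$ are orthogonal and have norm at most $\sqrt N$. Suppose that the algorithm stops early or that $\|\Pi_Dx_i\|^2<2\kappa N$. Then $\ip{x_i,z_j}^2/\|z_j\|^2\ge2\kappa N/D$ for some $j$. The rescaled vector $g$ in step 2 thus has $|\ip{g,x_i}|\ge\kappa N/D$. Clipping changes $g$ by at most $\|g\|^2=\kappa N/(2D)$ in $\ell_1$-norm, so the listed function is $\kappa/(2D)$-biased.

Otherwise $\|z_j\|^2\ge\kappa N$ for all $j$, and so $\|z_j\|_1\ge\ip{z_j,\sigma_j}=\|z_j\|^2\ge\kappa N$. Hence $\sum_u\|z(u)\|\ge\frac1D\sum_j\|z_j\|_1\ge\kappa N$. The vertices with $\|z(u)\|\ge\kappa/2$ contribute at least $\kappa N/2$ to this sum. Since $\sum_u\|z(u)\|^2\le N$, the Cauchy--Schwarz inequality shows that there are at least $\kappa^2N/4$ of them.
\end{proof}

In Lemmas~\ref{lem:diag}--\ref{lem:pure}, $z$ is any matrix that has its columns in the range of $\Pi$ and satisfies \eqref{eq:spread}. Then $\|y\|^2\le N/D$, and $\|M^{-j}z\|_F^2\le N$ for all $j\ge0$.

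\subsection{Many Tests Have Large Scores}

We first show that the contributions of distant branches are small in the sum-of-squares sense. They can add up to $z(u)$ only if they are correlated.

\begin{lemma}\label{lem:diag}
For $1\le j\le m\ell$, we have $\displaystyle\sum_{u,v:\ \dist(u,v)=j}\|z_{u,v}\|^2\le C\,16^{-j/\ell}N$.
\end{lemma}
\begin{proof}
Fix $u$ and $v$, and let $A$ be the diagonal projection on the coordinates in $A_{u,v}$. Telescoping gives
$$M^mAM^{-m}z-Az=\sum_{i=0}^{m-1}M^i(MA-AM)M^{-i-1}z .$$
Row $u$ of the left side is $z_{u,v}$, since $u\notin A_{u,v}$. On the right side, $M^i(u,p)\ne0$ implies $\dist(u,p)\le i\ell\le(m-1)\ell$. For such $p$, the entry $(MA-AM)(p,p')$ vanishes unless a path of length $\ell$ from $p$ to $p'$ passes through $v$. In that case $p,p'\in\Ball(v,\ell)$ and $i\ge j/\ell-1$. The entry is at most $M(p,p')$ in absolute value, and $\|M\|\le C$. Therefore
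$$\|z_{u,v}\|\le C\sum_{j/\ell-1\le i<m}\big\|(M^ie_u)|_{\Ball(v,\ell)}\big\|\cdot\big\|(M^{-i-1}z)|_{\Ball(v,\ell)}\big\|_F .$$
By the symmetry of $M$ and \eqref{eq:decay}, the squares of the first factor sum over $u$ to at most $K^{\ell+1}16^{-i}$, for each $v$. The squares of the second factor sum over $v$ to at most $K^{\ell+1}N$. So the $i$-th term, as a function of $(u,v)$, has $\ell_2$-norm at most $C4^{-i}\sqrt N$. The triangle inequality finishes the proof.
\end{proof}

Fix $s_0\ge1$ so that the bound in Lemma~\ref{lem:diag} is at most $\kappa^4N/256$ for all $j\ge s_0$. It is important that $s_0$, and hence $\gamma_1$, does not depend on $s$.

\begin{lemma}\label{lem:many}
If $m$ is large enough in terms of $s$, then $\Phi$ has at least $\gamma_1N$ non-isolated vertices.
\end{lemma}
\begin{proof}
Fix $u$. Let $v$ range over the vertices at distance $s_0$ from $u$, and $w$ over those at distance $s_0+s$. Write
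$$\sum_vz_{u,v}=z(u)-g_u,\qquad\sum_{w\in A_{u,v}}z_{u,w}=z_{u,v}-g_{u,v}.$$
The remainders $g_u$ and $g_{u,v}$ are sums of terms $M^m(u,p)y(p)$ with $p\in\Ball(u,s_0+s)$. By \eqref{eq:decay}, their norms are at most $4^{-m}\|y|_{\Ball(u,s_0+s)}\|_F$. Summing the scores, we get
$$\sum_w\psi(u,w)=\|z(u)\|^2-\sum_v\|z_{u,v}\|^2-\err(u),$$
where $\err(u)=\ip{g_u,z(u)}+\sum_v\ip{g_{u,v},z(u)-z_{u,v}}$. By the Cauchy--Schwarz inequality and Lemma~\ref{lem:diag}, $\sum_u|\err(u)|$ is at most $4^{-m}N$ times a constant that depends only on $K,s_0,s$. For large $m$ it is at most $\kappa^4N/256$.

By Markov's inequality, each of $\sum_v\|z_{u,v}\|^2$ and $|\err(u)|$ exceeds $\kappa^2/16$ for at most $\kappa^2N/16$ vertices $u$. By \eqref{eq:spread}, at least $\kappa^2N/8$ vertices $u$ therefore have $\sum_w\psi(u,w)\ge\kappa^2/8$. Each of them has a test with score at least $2\psi_0$. The segment of that test lies in $\Phi$ and starts at distance $s_0$ from $u$. A given starting vertex arises from at most $K^{s_0}$ vertices $u$.
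\end{proof}

\subsection{Tests with Large Scores Avoid Cross Edges}

The matrix $y$ depends on the random edges, so we cannot treat the two sides of an edge as independent. To get around this, we delete a small random set of cross edges in the analysis. The next lemma shows that $y$ is close to a member of a small family determined by the remaining graph. The squared error is proportional to the fraction of deleted edges, with a constant that does not depend on $m$ or $D$.

\begin{lemma}\label{lem:net}
Fix $D$ and $\xi,\beta'\in(0,1)$. To every graph $\Gamma'$ of maximum degree at most $K$ one can assign a set $\cN(\Gamma')$ of at most $e^{\beta'N}$ matrices $y'\in\R^{N\times D}$ with $\|y'\|^2\le N/D$, so that the following holds for large $L$ and small $\omega$. Fix $\Gamma$, $\Gamma_S$ and $y$ as above, and $\alpha\in[0,1]$. Let $X$ contain each cross edge of $\Gamma_S$ independently with probability $\alpha$. Then
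$$\E_X\min_{y'\in\cN(\Gamma_S\setminus X)}\|y-y'\|_F^2\le C(\alpha+\xi^2)N .$$
\end{lemma}
\begin{proof}
Let $j_0=\lceil\log_2(1/\xi)\rceil$, and let $\rho>0$ be small. Given $\Gamma'$, let $M'=T(\Gamma')/(4h)$. Let $\Pi'$ be the projection on the eigenvectors of $M'$ whose eigenvalues exceed $1/2$ in absolute value. If $\rank\Pi'>\rho N$, put $\cN(\Gamma')=\{0\}$. Otherwise, for each set $I$ of at most $\rho N$ vertices, let
$$\mathcal W_I=\operatorname{range}\Pi'+\operatorname{span}\{(M')^je_p:\ p\in I,\ 0\le j<j_0\}.$$
This space has dimension at most $(j_0+1)\rho N$. Consider the matrices with columns in $\mathcal W_I$ and squared operator norm at most $N/D$. They have Frobenius norm at most $\sqrt N$, so they contain a $\xi\sqrt N$-net of size at most $(3/\xi)^{D(j_0+1)\rho N}$. Let $\cN(\Gamma')$ be the union of these nets over $I$. For small $\rho$, it has at most $e^{\beta'N}$ elements.

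Now let $\Gamma'=\Gamma_S\setminus X$. We check the rank condition. The graph $\Gamma\setminus X$ has girth more than $L$. If $2j\ell+1\le L$, then Lemma~\ref{lem:tree} bounds the trace of $(T(\Gamma\setminus X)/4h)^{2j}$ by $16^{-j}N$. So $T(\Gamma\setminus X)/(4h)$ has at most $4^{-j}N$ eigenvalues of absolute value more than $1/2$. It differs from $M'$ in at most $C\omega N$ rows. By interlacing, $\rank\Pi'\le(4^{-j}+C\omega)N$, which is at most $\rho N$ for large $L$ and small $\omega$.

Let $M_S=T(\Gamma_S)/(4h)$, and let $I$ be the set of nonzero rows of $M-M_S$. Then $|I|\le C\omega N\le\rho N$. Telescoping gives
$$y=\sum_{j<j_0}(M')^j(M-M_S)M^{-j-1}y+\sum_{j<j_0}(M')^j(M_S-M')M^{-j-1}y+(M')^{j_0}M^{-j_0}y .$$
The columns of the first sum lie in $\mathcal W_I$. On the orthogonal complement of the range of $\Pi'$, the matrix $(M')^j$ has norm at most $2^{-j}$. So the projection $\tilde y$ of $y$ on $\mathcal W_I$ satisfies
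$$\|y-\tilde y\|_F\le\sum_{j<j_0}2^{-j}\big\|(M_S-M')M^{-j-1}y\big\|_F+\xi\sqrt N .$$

We have $\|M_S-M'\|\le C$. Column $p$ of $M_S-M'$ vanishes unless an edge of $X$ lies within $\Gamma_S$-distance $r$ of $p$, and this has probability at most $C\alpha$. Hence $\E_X\|(M_S-M')g\|_F^2\le C\alpha\|g\|_F^2$ for every fixed matrix $g$. The matrices $M^{-j-1}y$ do not depend on $X$, so $\E_X\|y-\tilde y\|_F^2\le C(\alpha+\xi^2)N$. Finally, $\|\tilde y\|\le\|y\|$, so $\tilde y$ is within $\xi\sqrt N$ of the net.
\end{proof}

\begin{lemma}\label{lem:pure}
Fix $s$ and $\eta>0$. Let $m$ be large enough, and then let $D$ be large enough. With overwhelming probability, the following holds for every clean graph $G_c$ and every $z$. At most $\eta N$ cross edges lie on segments of tests with score at least $\psi_0$.
\end{lemma}
\begin{proof}
Let
$$r_1=2m\ell,\qquad\alpha=\tfrac14K^{-2r_1-2},\qquad\psi_1=\tfrac12\psi_0(2\Lambda)^{-2m},\qquad t=\lceil\alpha\eta N/16\rceil .$$
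Take the sets $\cN$ from Lemma~\ref{lem:net} with $\xi^2=\alpha$ and $\beta'=\alpha\eta/32$. Let $X$ be as in that lemma, and let $\Gamma'=\Gamma_S\setminus X$. For $y'\in\cN(\Gamma')$, call a pair of vertices \emph{$y'$-correlated} if there are $p$ within $\Gamma'$-distance $r_1$ of one of them and $p'$ within $\Gamma'$-distance $r_1$ of the other with $|\ip{y'(p),y'(p')}|>\psi_1$.

\medskip\noindent\emph{Step 1: few edges of $X$ are correlated.} We show that, with overwhelming probability over $F$ and $B$, every admissible $S$ satisfies
\begin{equation}\label{eq:fewcorr}
\E_X\max_{y'\in\cN(\Gamma')}\#\{\text{$y'$-correlated edges in }X\}\le\alpha\eta N/8 .
\end{equation}
Fix $S$, and consider the joint distribution of $F$, $B$ and $X$. We generate $X$ by tossing a coin for every cross pair. For any set $X_0$ of $t$ cross pairs,
\begin{equation}\label{eq:insert}
\Pr(X_0\subset X\mid\Gamma')\le(2a/n)^t .
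\end{equation}
To see this, take an outcome with $X_0\subset X$ and delete $X_0$ from $B$. The endpoints of these edges are not heavy in $G_S$, so the set of heavy vertices does not change, and neither does $\Gamma'$. This map is injective, and it multiplies the probability of the outcome by at least $(n/2a)^t$.

Now condition on $\Gamma'$ and fix $y'\in\cN(\Gamma')$. We have
$$\sum_{p,p'}\ip{y'(p),y'(p')}^2=\|(y')^{\top}y'\|_F^2\le D\,(N/D)^2=N^2/D .$$
So there are at most $n_1=K^{2r_1+2}N^2/(D\psi_1^2)$ correlated pairs. By \eqref{eq:insert}, $X$ contains $t$ of them with probability at most $(2ean_1/(nt))^t$. This is at most $e^{-t}$ for large $D$.

Since $|\cN(\Gamma')|\le e^{t/2}$, the maximum in \eqref{eq:fewcorr} reaches $t$ with probability at most $e^{-t/2}$. By Markov's inequality, with probability at least $1-e^{-t/4}$ over $F$ and $B$, it does so with probability at most $e^{-t/4}$ over $X$. Its expectation over $X$ is then at most $t+KNe^{-t/4}\le\alpha\eta N/8$. A union bound over $S$ completes this step.

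\medskip\noindent\emph{Step 2: large scores force correlated edges.} Fix $F$ and $B$ for which \eqref{eq:fewcorr} holds, and fix $G_c$, $S$ and $z$. Suppose that more than $\eta N$ cross edges lie on segments of tests with score at least $\psi_0$. Choose one such test $(u,w)$ for each of these edges.

We first discard some edges. By the choice of $s_0$,
$$\sum_u\Big(\|z(u)\|^2+\sum_{\dist(u,v)=s_0}\|z_{u,v}\|^2+\sum_{\dist(u,w)=s_0+s}\|z_{u,w}\|^2\Big)\le3N .$$
Let $Q^2=48K^{s_0+s+1}/\eta$. The bracket exceeds $Q^2/4$ for at most $12N/Q^2$ vertices $u$, and their tests account for at most $\eta N/4$ edges. We discard those edges. For the other tests, both $z_{u,w}$ and $z(u)-z_{u,v}$ have norm at most $Q$. We also discard the edges within distance $r_1$ of a vertex at which $\Gamma$ and $\Gamma_S$ differ. For small $\omega$, at least $\eta N/2$ edges remain, and they are cross edges of $\Gamma_S$.

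Now sample $X$, and let $y'\in\cN(\Gamma')$ be closest to $y$. Call a remaining edge $e$ \emph{isolated} if $e\in X$ and no other edge of $X$ has an endpoint within distance $2r_1$ of $e$. By the choice of $\alpha$, this has probability at least $\alpha/2$. So the expected number of isolated edges is at least $\alpha\eta N/4$.

Let $e$ be isolated and not $y'$-correlated, and let $(u,w)$ be its test. In the double sum \eqref{eq:score}, the vertices $p$ and $p'$ are within $\Gamma'$-distance $r_1$ of the two different endpoints of $e$. The row sums of $M^m$ are at most $(2\Lambda)^m$. So if we replace $y$ by $y'$, the score becomes at most $(2\Lambda)^{2m}\psi_1=\psi_0/2$.

Let $\Ball(e,r_1)$ be the set of vertices within distance $r_1$ of $e$. It contains $\Ball(u,m\ell)$. By \eqref{eq:decay}, the replacement moves each of $z_{u,w}$ and $z(u)-z_{u,v}$ by at most
$$\Delta_e=4^{-m}\big\|(y-y')|_{\Ball(e,r_1)}\big\|_F .$$
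Hence $2Q\Delta_e+\Delta_e^2\ge\psi_0/2$, which gives $\Delta_e\ge\psi_2$ for $\psi_2=\min(1,\psi_0/(4Q+2))$. Note that $\psi_2$ does not depend on $m$.

The sets $\Ball(e,r_1)$ of different isolated edges are disjoint. So at most $\|y-y'\|_F^2/(16^m\psi_2^2)$ isolated edges are not correlated. By Lemma~\ref{lem:net}, the expectation of this bound is at most $C\alpha N/(16^m\psi_2^2)$, which is at most $\alpha\eta N/16$ for large $m$. The expected number of correlated edges in $X$ is then at least $3\alpha\eta N/16$. This contradicts \eqref{eq:fewcorr}.
\end{proof}

\subsection{Proofs of the Main Theorems}

\begin{proof}[Proof of Theorem~\ref{thm:spectral}]
Let $\beta=\beta(\gamma_1)$. Choose $s\ge1/\beta$ so that $V$ has at most $e^{\beta N/3}$ subsets of size at most $N/s$. Let $\eta=\beta/(2K^{2s+1})$. Choose $m$ and $D$ as in Lemmas~\ref{lem:many} and~\ref{lem:pure}.

Suppose that the list has no function with the stated bias. By Theorem~\ref{thm:structure} and Lemma~\ref{lem:greedy}, $z$ satisfies \eqref{eq:spread}. We check the four conditions for $\pi_3$.

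The domain of $\pi_3$ contains all non-isolated vertices of $\Phi$, so (G1) follows from Lemma~\ref{lem:many}. The $\Phi$-balls of radius $s$ around the anchors are disjoint, and each contains a whole segment. So there are at most $N/s$ anchors, and (G2) holds. By Lemma~\ref{lem:pure}, $\Phi$ has at most $\eta N$ cross edges. A vertex can be in a different community from its anchor only if it is within $\Phi$-distance $2s$ of one of them. There are at most $2K^{2s+1}\eta N=\beta N$ such vertices, so (G3) holds.

It remains to build the catalog. Apply Lemma~\ref{lem:net} again, now with $\beta'=\beta/3$ and a small $\xi$. For each admissible $S$ and each $y'\in\cN(\Gamma_S)$, define scores $\psi'$ by the double sum in \eqref{eq:score}, with $\Gamma_S$ and $y'$ in place of $\Gamma$ and $y$. We skip the vertices $u$ whose ball of radius $m\ell$ in $\Gamma_S$ is not a tree. The thresholds $\vartheta_{u,w}$ then define a graph $\Phi'$.

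For each set of at most $N/s$ anchors, put in the catalog the map that sends a vertex to the first anchor within $\Phi'$-distance $2s$. This catalog has at most $e^{\beta N}$ members. It depends only on $(H,F,B)$ and the thresholds.

Let $S$ be the witness of $G_c$. By Lemma~\ref{lem:net} with $\alpha=0$, some $y'\in\cN(\Gamma_S)$ has $\|y-y'\|_F\le C\xi\sqrt N$. Below, $O(\cdot)$ hides constants that may depend on $m$ and $s$, but not on $\xi$ or $\omega$. For all but $O(\omega N)$ vertices $u$, the graphs $\Gamma$ and $\Gamma_S$ agree within distance $m\ell+r$ of $u$. The tests at these vertices are given by the same bounded local quadratic forms in $y$ and in $y'$. So the sum of $|\psi-\psi'|$ over these tests is
$$O\big(\|y-y'\|_F\,(\|y\|_F+\|y'\|_F)\big)=O(\xi N).$$

The thresholds are independent of $\psi$ and $\psi'$. A test therefore has different outcomes under $\psi$ and $\psi'$ with probability at most $|\psi-\psi'|/\psi_0$, independently of the other tests. By the Chernoff bound, with overwhelming probability $\Phi$ and $\Phi'$ differ in $O((\xi+\omega)N)$ edges. This is at most $\eta N$ for small $\xi$ and $\omega$.

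Compare $\pi_3$ with the member of the catalog built from $\Phi'$ and the same anchors. They can differ only within $\Phi$-distance $2s$ of an endpoint of one of these edges, hence at no more than $\beta N$ vertices. So (G4) holds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:list}]
We split $G$ as in Section~\ref{sec:split}. We run the Cleaning Algorithm on $E_1$ and the Spectral Algorithm on $G_c$. Then we run the Group Algorithm on $\pi_1,\pi_2,\pi_3$, with $\gamma=\zeta,\gamma_0/2,\gamma_1$ respectively and with $\beta=\beta(\gamma)$. We skip any grouping that is empty or undefined, and add the results to the list. The list has constant size, and the running time is polynomial.

Take $\eps$ smaller than the three values of $\beta$. By Theorems~\ref{thm:cleaning} and~\ref{thm:spectral}, with overwhelming probability either the Spectral Algorithm lists a biased function or one of the three groupings is good. In the second case, Theorem~\ref{thm:groups} gives a biased function. All biases are constants that depend only on $a,b,k$. The total failure probability is at most $e^{-cN}$ for some constant $c>0$, and we replace $\eps$ by $\min(\eps,c)$.
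\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $f_1,\dots,f_q$ be the list from Theorem~\ref{thm:list}, and let $\delta_1$ be its constant $\delta$. Put $g=\frac1q\sum_j\lambda_jf_j$, where the $\lambda_j$ are independent and uniform in $[-1,1]$. Suppose that $|\ip{f_j,x_i}|\ge\delta_1N$. Then $\ip{g,x_i}$ is an affine function of $\lambda_j$ with slope at least $\delta_1^2N$ in absolute value. So $|\ip{g,x_i}|\ge\eta\delta_1^2N$ with probability at least $1-\eta$. As $\sum_ix_i=0$, some community $i$ then has $\ip{g,x_i}\ge\eta\delta_1^2N/k$.

Let $\bar g$ be the average of $g$. Put each vertex $u$ into $V_1$ independently with probability $\frac1k+\frac{g(u)-\bar g}{2k}$. Then $\E|V_1|=n$ and $\E|V_1\cap V_i^*|=n/k+\ip{g,x_i}/(2k)$. Adjust $V_1$ to size exactly $n$, and split the other vertices arbitrarily into $V_2,\dots,V_k$. With probability $1-o(1)$ the adjustment moves $o(N)$ vertices, and $|V_1\cap V_i^*|=n/k+\Delta$ with $\Delta\ge\eta\delta_1^2N/(3k^2)$.

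Match $V_i^*$ with $V_1$, and match the other sets uniformly at random. The expected number of correctly placed vertices is
$$\frac nk+\Delta+\frac{N-2n+n/k+\Delta}{k-1}=n+\frac{k\Delta}{k-1}.$$
So the agreement is at least $1/k+\delta\eta$, with $\delta=\delta_1^2/(3k^2)$. The bound on the expected agreement follows by taking $\eta=1/2$.
\end{proof}

\section{KL-divergence}\label{sec:KL}

\begin{proof}[Proof of Theorem~\ref{thm:KL}]
For the first part we follow \citet{MMV16}. Fix a strategy for corrupting vertices; we may assume that it is deterministic. Failure of the algorithm is then an event determined by $G_0$ and the coins of the algorithm. Let $p$ and $p'$ be its probabilities under $\mathcal P$ and $\mathcal G$. Theorem~\ref{thm:list} gives $p\le e^{-\eps N}$. By the data processing inequality, with natural logarithms,
$$\lambda N\ge p'\ln\frac{p'}{p}+(1-p')\ln\frac{1-p'}{1-p}\ge p'\eps N-\ln2 .$$
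Hence $p'\le\lambda/\eps+o(1)$.

For the second part, fix the coins of the adversary. For each possible message, consider the adversary who always acts as if it had received that message. It sets $p_{uv}=1$ on the added pairs and $p_{uv}=0$ on the erased pairs, so it satisfies Definition~\ref{def:model}. Against this adversary, followed by the worst corruption of $\eps N$ vertices, the algorithm fails with probability at most $e^{-\eps N}$. A union bound over at most $2^{\eps N}$ messages completes the proof.
\end{proof}

\appendix

\section{Concentration Inequalities}\label{sec:conc}

\subsection{Functions of Sparse Random Graphs}

\begin{fact}\label{fact:lip}
Let $Y$ be a function of independent Bernoulli variables with means $p_1,p_2,\dots$. Suppose that changing one variable changes $Y$ by at most $c$. Then
$$\Pr(|Y-\E Y|\ge t)\le2\exp\Big(-\frac{t^2}{2c^2\sum_ip_i+2ct/3}\Big).$$
\end{fact}
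This is the inequality of \citet{Fre75} for the Doob martingale of $Y$. Its $i$-th increment is at most $c$ in absolute value and has conditional variance at most $c^2p_i$. In our applications $\sum_ip_i=O(N)$.

\begin{lemma}\label{lem:sparse}
Consider a graph on $V$ with independent edges, each of probability at most $c/N$. For every $\rho>0$ there is $\beta>0$ such that, with overwhelming probability, every set of at most $\beta N$ vertices meets at most $\rho N$ edges.
\end{lemma}
\begin{proof}
A fixed set meets at most $c\beta N$ edges in expectation. If $6c\beta\le\rho$, the Chernoff bound shows that it meets more than $\rho N$ edges with probability at most $2^{-\rho N}$. There are at most $e^{\beta\ln(e/\beta)N}$ sets, so a union bound applies for small $\beta$.
\end{proof}

\subsection{Short Cycles}

\begin{lemma}\label{lem:cycles}
With overwhelming probability, the following holds for every admissible $S$. Some set of at most $L\eps N$ vertices meets every cycle of length at most $L$ in $(H\cup F\cup B)-S$ that uses an edge of $F\cup B$.
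\end{lemma}
\begin{proof}
Fix $S$. Such a cycle consists of $j\ge1$ edges of $F\cup B$ and $j$ paths in $H-S$, possibly of length zero. There are $O(N^j)$ choices for the paths, since $H-S$ has bounded degree. The $j$ edges are present with probability at most $(a/n)^j$. So the probabilities of all these configurations add up to at most a constant $\lambda$.

Vertex-disjoint configurations are independent. Hence $t=\lceil\eps N\rceil$ vertex-disjoint cycles are present with probability at most $\lambda^t/t!$, which is less than $4^{-N}$ for large $n$. Take a union bound over at most $2^N$ sets $S$. The vertices of a maximal family of disjoint cycles form the required set.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:Fpaths}}

\begin{proof}
The neighborhood of a vertex in $F$ converges in distribution to a Galton--Watson tree with $\mathrm{Poisson}(\mu)$ offspring. Let $Z_j$ be the size of generation $j$. Since $\mu>1$, the martingale $Z_j/\mu^j$ is bounded in $L^4$; let $c_1=\sup_j\E(Z_j/\mu^j)^4\ge1$. At most $\sum_{j=0}^\ell Z_jZ_{\ell-j}$ paths of length $\ell$ contain the root. The second moment of this sum is at most $c_1(\ell+1)^2\mu^{2\ell}$.

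Delete the edges of $F$ at vertices whose degree exceeds a large constant. We choose this constant so that, after the same operation on the tree, the expected number of paths of length $\ell$ starting at the root is at least $0.9\mu^\ell$. Let $n_w$ be the number of remaining paths that contain $w$.

The number of remaining paths and the sum $\sum_wn_w^2$ are sums of bounded local functions. Each changes by $O(1)$ when one edge of $F$ changes. By Fact~\ref{fact:lip}, with overwhelming probability at least $0.8\mu^\ell N$ paths remain, and $\sum_wn_w^2\le2c_1(\ell+1)^2\mu^{2\ell}N$.

Let $c_0=1/(100c_1)$. By the Cauchy--Schwarz inequality, a set of at most $3\gamma_0N$ vertices meets at most $\sqrt{6c_0c_1}\,\mu^\ell N\le0.3\mu^\ell N$ of the remaining paths.
\end{proof}

\section{Proof of Lemma~\ref{lem:walks}}\label{sec:walks}

\begin{proof}
In this proof, $O(\cdot)$ may depend on $K_1$. For a colored walk $P$, let $w(P)$ be the product of its step weights. Since $H_S$ has bounded degree, $\sum_Pw(P)=O(N)$.

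The $\mathsf F$-steps and $\mathsf B$-steps cut a colored walk into pieces. Each piece is a path in $H_S$, possibly a single vertex, because $H_S$ has girth more than $L$. Call the walk \emph{spread} if its pieces are at pairwise $H_S$-distance more than $2r$. A spread walk is a path. In a walk that is not spread, some step of weight $O(1/n)$ must land in a set of $O(1)$ vertices determined by the earlier steps. So these walks have total weight $O(1)$.

Similarly, the expected number of paths in $G_S$ with an edge that belongs to two of $H_S,F,B$ is $O(1)$. Up to $O(1)$, we may therefore count spread colored walks whose steps belong to the graphs named by their colors.

A spread walk $P$ is present with probability $w(P)$. Condition on this event. The values $\type_r(v_i,X_i)$ are found by exploring from each $v_i$ to depth $r$, without using the edges of $P$. These explorations visit $O(1)$ vertices in expectation, and each pair is an edge of $F\cup B$ with probability $O(1/n)$. So, with probability $1-o(1)$, every edge of $F\cup B$ that they find leads to a vertex at $H_S$-distance more than $2r$ from all vertices seen so far, including those of $P$.

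On this event no vertex is reached twice, because $P$ is spread and the girth of $H_S$ exceeds $2r+\ell+1$. Different explorations then examine disjoint sets of pairs, apart from pairs of visited vertices. With probability $1-o(1)$, the latter contain no further edge of $F\cup B$.

Hence the explorations can be coupled, with probability $1-o(1)$, to independent explorations in unconditioned copies of $G_S$, where the $i$-th one starts at $v_i$ and avoids $X_i^{\mathsf H}$. The conditional probability that $P$ has type $\bt$ is thus
$$\prod_i\Pr\big(\type_r(v_i,X_i^{\mathsf H})=t_i\big)+o(1),$$
uniformly in $P$. Multiplying by $w(P)g(v_0,v_j)$ and summing over $P$ gives the first statement. Summing only over the walks whose steps all have color $\mathsf F$ gives the second.
\end{proof}

\section{Lower Bounds}\label{sec:lb}

In this section, we explain how known lower bounds apply to our theorems. They are stated for independent uniform community labels. That model is obtained from ours by moving $o(N)$ vertices to other communities and resampling their edges, which is a corruption of $o(N)$ vertices. So our algorithms work in that model, and its lower bounds apply to Definition~\ref{def:model} for every $\eps>0$.

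If \eqref{eq:KS} fails, weak recovery in the exact model is impossible for $k=2$ \citep{MNS15}. Below the threshold, it is also impossible for $k=3,4$ when the degree is large \citep{MSS23}, and a recent preprint proves this for $k=3$ and all degrees \citep{OAI26}. In these cases the threshold in Theorem~\ref{thm:main} is optimal, even for algorithms with unbounded running time.

For two communities and every average degree greater than $1$, \citet{MPW16} give parameters that satisfy \eqref{eq:KS} and a monotone adversary that makes weak recovery impossible. Their adversary selects certain vertices of degree two whose edges are both cross edges, and deletes these edges. This is the same as erasing all cross pairs at the selected vertices, and the selected set can be described with $N$ bits. So, for those parameters, the message length $\lfloor\eps N\rfloor$ in Theorem~\ref{thm:KL} cannot be raised to $N$.

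\end{document}
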